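\documentclass[12pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathrsfs}
\usepackage{hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\OOO}{\mathscr{O}}
\newcommand{\III}{\mathscr{I}}
\newcommand{\MMM}{\mathscr{M}}
\newcommand{\QQQ}{\mathscr{Q}}
\newcommand{\ka}{\kappa_{\mathrm{a}}}
\newcommand{\Bs}{\operatorname{Bs}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\Alb}{\operatorname{Alb}}
\newcommand{\diag}{\operatorname{diag}}

\renewcommand\labelenumi{\rm (\roman{enumi})}
\renewcommand\theenumi{\rm (\roman{enumi})}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{claim}[subsection]{Claim}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{theorem}[subsection]{Theorem}
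\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{remark}[subsection]{Remark}
\newtheorem{setup}[subsection]{Setup}

\title[Unirationality and surface sections]{Unirationality of varieties whose surface sections are not of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a rationally connected projective variety whose general surface section is not of general type is unirational, unless it is a quartic hypersurface. The dimension and the singularities are arbitrary. For quartics the problem reduces to $\QQ$-factorial terminal ones of dimension three and four. As an application, every singular Fano threefold with canonical Gorenstein singularities and anticanonical degree at least $6$ is unirational.
\end{abstract}
\maketitle

\section{Introduction}
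\label{sec:intro}

A \textit{surface section} of a variety $V\subset\PP^N$ of dimension $n$ is its intersection with a general linear subspace of codimension $n-2$. Varieties whose surface sections are rational, K3 or Enriques surfaces have been studied since Fano. They include all anticanonically embedded Fano threefolds.

For smooth Fano threefolds, unirationality is established family by family, apart from a few families of small degree (see \cite{IP99}, and \cite{Mas26} for recent progress). This approach is not available for singular varieties, which are not classified. Prokhorov \cite[Theorem~7.1]{Pro26} proved that a singular double Veronese cone with terminal Gorenstein singularities is unirational. We extend this theorem to all singular Fano threefolds with canonical Gorenstein singularities of degree at least $6$. The main step is a result valid in every dimension.

\subsubsection*{Surface sections.}
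Let $V\subset\PP^N$ be rationally connected, with arbitrary singularities, and suppose that its surface section is not of general type. If $V$ is not a quartic hypersurface, then $V$ is unirational (Theorem~\ref{thm:main}). This covers all rationally connected varieties of codimension $c\ge2$ and degree at most $2c+2$, and all those with Enriques surface sections (Corollary~\ref{cor:main}).

\subsubsection*{Quartics and $\QQ$-factoriality.}
A rationally connected quartic hypersurface is unirational, or it is birational to the product of a projective space and a $\QQ$-factorial terminal quartic of dimension $3$ or $4$ (Theorem~\ref{thm:quartic}). In particular, a rationally connected quartic threefold that is not terminal, or not $\QQ$-factorial, is unirational.

\subsubsection*{Fano threefolds.}
A singular Fano threefold $X$ with canonical Gorenstein singularities and $(-K_X)^3\ge6$ is unirational (Theorem~\ref{thm:Fano}).

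\medskip
We do not settle the classical case of $\QQ$-factorial terminal quartic threefolds and fourfolds. Smooth double Veronese cones and sextic double solids are not treated here either.

Several special cases were known. Varieties with ruled surface sections were studied by Fano and Morin, and with complete proofs in \cite{CF93} and \cite{CF23}; we include a short argument for this case. Tangent lines were used by Enriques \cite{Enr12} for the general intersection of a quadric and a cubic, and by Morin for the general quartic fivefold (see \cite{CM98}). For extensions of this construction see \cite{Zak07}, where isolated double points are allowed, and \cite{Che25}. We show that it works for all canonical singularities. Our reduction to varieties with canonical curve sections follows Alexeev's work on threefolds \cite{Ale94}. The minimal model program was applied to rationality questions for singular Gorenstein Fano threefolds in \cite{Kal12} and \cite{Pro19}.

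Section~\ref{sec:prelim} contains notation and general lemmas. Section~\ref{sec:pencil} gives a criterion for unirationality in terms of pencils. In Section~\ref{sec:adj} we run the minimal model program and reduce to varieties whose curve sections are canonical curves of some genus $g$. Section~\ref{sec:lines} deals with tangent lines for $g=3$ and $4$, and Section~\ref{sec:main} proves the main theorem by induction on $g$. Quartics and Fano threefolds are considered in Sections~\ref{sec:quartic} and~\ref{sec:Fano}.

\section{Preliminaries}
\label{sec:prelim}

The ground field is $\CC$, and varieties are integral. Embedded varieties are assumed to span the ambient space. The Kodaira dimension and the rational connectedness of a singular variety are those of a resolution.

\subsection*{Notation}
\begin{itemize}
\item $V\subset\PP^N$ is a variety of dimension $n\ge3$, and $r:=n-2$;
\item $\TT_xV$ is the embedded tangent space at a smooth point $x$;
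\item $\ka(V)$ is the Iitaka dimension of $K_W+rM$, where $W\to V$ is a resolution and $M$ is the pull-back of a hyperplane; it does not depend on $W$;
\item $\KK:=\CC(t)$.
\end{itemize}

The following facts are used without further reference. A variety of Fano type is rationally connected \cite{Zha06}. If it is $\QQ$-factorial, then it is a Mori dream space \cite{BCHM}. A geometrically rationally connected variety over $\KK$ has a dense set of $\KK$-points (\cite{GHS03}, \cite[IV.6.10]{Kol96}). Finally, suppose that $V$ is rationally connected and has a dominant rational map to a surface whose general fibers are unions of linear spaces. Then $V$ is rational, because the base of the Stein factorization is a rational surface.

\begin{lemma}
\label{lemma:lift}
Let $W$ be a smooth projective $n$-fold and let $\MMM\subset|M|$ be a base point free system with $M$ big. Let $S$ be the intersection of $r$ general members. Suppose that $D$ is a divisor with
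\[
D-K_W-rM\equiv P+\Delta,
\]
where $P$ is a nef and big $\QQ$-divisor, and $\Delta$ has simple normal crossing support and coefficients in $[0,1)$. Then $H^0(W,D)\to H^0(S,D|_S)$ is surjective. Moreover, $h^1(\OOO_S)=h^1(\OOO_W)$.
\end{lemma}

\begin{proof}
Let $W_i$ be the intersection of $i<r$ general members. On $W_i$ we have
\[
D-M-K_{W_i}\equiv P+(r-1-i)M+\Delta.
\]
Kawamata--Viehweg vanishing gives $H^1(W_i,D-M)=0$, and also $H^j(W_i,-M)=0$ for $j\le2$. Both assertions follow.
\end{proof}

\begin{setup}
\label{setup:pair}
Let $X$ be a $\QQ$-factorial projective $n$-fold. Let $\MMM\subset|M|$ be a linear system without fixed components that defines a generically finite map. Choose a log resolution $p:W\to X$ on which the proper transform $\MMM_W\subset |M_W|$ is base point free, and write
\begin{equation}
\label{eq:N}
K_W+rM_W=p^*(K_X+rM)+N.
\end{equation}
Suppose that the pair $(X,r\MMM)$ is terminal, that is, every $p$-exceptional divisor has positive coefficient in $N$. Let $S_W$ be the intersection of $r$ general members of $\MMM_W$, and let $S$ be the normalization of $p(S_W)$.
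\end{setup}

\begin{lemma}
\label{lemma:surface}
The surface $S$ is smooth, and $N|_{S_W}$ is the discrepancy divisor of $S_W\to S$. In particular, $K_S\sim_\QQ(K_X+rM)|_S$. The set $\Bs\MMM$ is finite and lies on $p(S_W)$.
\end{lemma}

\begin{proof}
Put $Z:=p(\Supp N)$. Then $Z\supset\Bs\MMM$, and $p$ is an isomorphism outside $Z$. Let $W_i$ be the intersection of $i$ general members of $\MMM_W$, and let $X_i$ be the normalization of $p(W_i)$. We show by induction on $i\le r$ that the preimage $Z_i\subset X_i$ of $Z$ has codimension at least $2$.

Suppose that this holds for $i$. Then the pull-back $\MMM_i$ of $\MMM$ to $X_i$ has no fixed components, and $\Supp N|_{W_i}$ is the exceptional locus of $W_i\to X_i$. By adjunction and \eqref{eq:N}, the pair $(X_i,(r-i)\MMM_i)$ is terminal, with discrepancy divisor $N|_{W_i}$. In particular, $X_i$ is smooth in codimension $2$. If $i<r$, then $\Bs\MMM_i$ has codimension at least $3$, since the blowup of a component of codimension $2$ would have discrepancy at most $0$. So a general member of $\MMM_i$ meets $Z_i$ in a set of codimension at least $3$ in $X_i$. This member is the image of $W_{i+1}$, which completes the induction step.

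Thus $S=X_r$ is a terminal surface and $Z_r$ is finite. We have also shown that $p(S_W)$ is the intersection of $r$ members of $\MMM$.
\end{proof}

\begin{lemma}
\label{lemma:Hilb}
Let $F$ be a smooth projective rationally connected variety of dimension $f\ge1$ and let $M$ be a nef and big divisor. Suppose that $h^0(K_F+jM)=0$ for $1\le j\le s$. Then $f\ge s$, and the following holds:
\begin{enumerate}
\item if $f=s$, then $M^f=1$;
\item if $f=s+1$ and $h^0(K_F+fM)=1$, then $M^f=2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The polynomial $\chi(K_F+tM)$ has leading term $M^ft^f/f!$ and takes the value $(-1)^f$ at $0$. By vanishing it equals $h^0(K_F+tM)$ for $t\ge1$. Hence $f\ge s$. In case (i) the polynomial is $\prod_{j=1}^f(t-j)/f!$, and in case (ii) it is $(2t-f)\prod_{j=1}^{f-1}(t-j)/f!$.
\end{proof}

\begin{lemma}
\label{lemma:Clifford}
Suppose that $V$ has codimension $c$ and degree $d\le2c+2$. Then either $\ka(V)=-\infty$, or a general curve section of $V$ is a smooth canonical curve of genus $c+2$.
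\end{lemma}

\begin{proof}
Let $C$ be the normalization of a general curve section and let $\gamma$ be its genus. We have $h^0(\OOO_C(1))\ge c+2$. If $\OOO_C(1)$ is special, then equality holds in Clifford's theorem. Since $\OOO_C(1)$ defines a birational map, we get the second alternative. Otherwise $\gamma\le d-c-1$, and then
\[
(K_W+rM)\cdot M^{n-1}=2\gamma-2-d<0.\qedhere
\]
\end{proof}

\section{Pencils}
\label{sec:pencil}

\begin{proposition}
\label{prop:pencil}
Let $V\subset\PP^N$ be rationally connected. Suppose that $V$ has a dominant rational map to a curve such that, for every component $F$ of a general fiber, a general curve section of $F$ has geometric genus at most $1$. Then $V$ is unirational.
\end{proposition}

\begin{proof}
After Stein factorization the general fiber $F$ is irreducible and the base is $\PP^1$. Put $m:=\dim F\ge2$ and $d:=\deg F$. Let $\tilde F\to F$ be a resolution, $M$ the hyperplane class, and $C\subset\tilde F$ the preimage of a general curve section. By vanishing, $H^1(\OOO_{\tilde F})$ injects into $H^1(\OOO_C)$.

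Suppose that $h^1(\OOO_{\tilde F})=1$. Then $C\to\Alb(\tilde F)$ is an isogeny. It induces a connected \'etale cover of $\tilde F$ that has a section over $C$. There are finitely many isogenies onto $\Alb(\tilde F)$ of given degree, so the preimage of $C$ in this cover is irreducible by Bertini's theorem. Hence the isogeny is an isomorphism. Thus the general Albanese fibers have degree $1$, that is, they are linear spaces. The relative Albanese map shows that $V$ is rational.

Now let $h^1(\OOO_{\tilde F})=0$. A surface section of $\tilde F$ is regular and satisfies $K\cdot M<0$, so it is rational. Therefore $F$ is rationally connected, and the generic fiber $F_\eta$ has a dense set of $\KK$-points. It suffices to show that $F_\eta$ is $\KK$-unirational.

If $C$ is rational, project $F_\eta$ from a general linear space of codimension $m$ through a general $\KK$-point. The generic fiber of $F_\eta\dashrightarrow\PP^{m-1}$ is a curve of genus $0$ with a smooth rational point. So $F_\eta$ is rational.

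Let $C$ be elliptic. All the linear sections of $\tilde F$ of dimension at least $2$ are regular, so $h^0(\tilde F,M)=d+m-1$. Hence $|M|$ maps $F_\eta$ birationally onto a variety of degree $d\ge3$ and codimension $d-2$. Projection from a general point of a variety of codimension at least $2$ is birational and lowers the degree by one. So $F_\eta$ is $\KK$-birational to a cubic hypersurface. If this cubic is a cone, we replace it by its base. We obtain either a rational plane cubic, or a cubic of dimension at least $2$ that is not a cone and has a smooth $\KK$-point. The latter is unirational by \cite{Kol02}.
\end{proof}

\section{The adjoint divisor}
\label{sec:adj}

In this section $V\subset\PP^N$ is rationally connected. Take a resolution of $V$ and run the $(K+rM)$-minimal model program with scaling. Since $rM$ is $\QQ$-linearly equivalent to a big klt boundary, it terminates \cite{BCHM}. We get a pair $(X,r\MMM)$ as in Setup~\ref{setup:pair}, where $\MMM$ is the transform of the system of hyperplane sections, and a contraction
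\[
\varphi:X\longrightarrow B.
\]
If $\ka(V)=-\infty$, then $\dim B<n$ and $-(K_X+rM)$ is $\varphi$-ample. Otherwise $K_X+rM$ is the pull-back of an ample $\QQ$-divisor and $\dim B=\ka(V)$. The smooth surface $S$ of Lemma~\ref{lemma:surface} is birational to a surface section of $V$.

\begin{proposition}
\label{prop:adj}
If $\ka(V)\ge2$, then the surface section of $V$ is of general type. If $\ka(V)=1$ or $-\infty$, then $V$ is unirational.
\end{proposition}

\begin{proof}
The surface $S$ passes through a general point of $X$ with a general tangent plane. So its image in $B$ has dimension $\min(2,\dim B)$. The first assertion now follows from Lemma~\ref{lemma:surface}. For the second one there are three cases.

\subsection*{Case $\dim B\ge2$.}
Here $\ka(V)=-\infty$. A resolution of a general fiber of $\varphi$ satisfies the assumptions of Lemma~\ref{lemma:Hilb} with $s=r$. So $\dim B=2$ and the fibers are mapped to linear spaces in $V$. Hence $V$ is rational.

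\subsection*{Case $\dim B=1$.}
The divisor $K_S$ has non-positive degree on a general fiber of $S\to B$. This fiber is a general curve section of a general fiber of $\varphi$. So Proposition~\ref{prop:pencil} applies.

\subsection*{Case $\dim B=0$.}
The divisor $A:=-(K_X+rM)$ is ample, so $S$ is a smooth del Pezzo surface. Put $D:=-(K_W+rM_W)+\lceil2N\rceil$. Then
\[
D-K_W-rM_W\equiv2p^*A+(\lceil2N\rceil-2N).
\]
The restriction $D|_{S_W}$ is the sum of the pull-back of $-K_S$ and the effective exceptional divisor $(\lceil2N\rceil-N)|_{S_W}$. By Lemma~\ref{lemma:lift}, the map $H^0(W,D)\to H^0(S,-K_S)$ is surjective. So a general pencil in $|D|$ cuts out a general anticanonical pencil on a general $S$. This is a pencil of elliptic curves, and Proposition~\ref{prop:pencil} applies again.
\end{proof}

It remains to study the case $\ka(V)=0$.

\begin{lemma}
\label{lemma:ACM}
Suppose that a general curve section $C$ of a variety $V$ is a smooth canonical curve. Then $V$ is normal and Gorenstein, $K_V\sim-rH$ for a hyperplane section $H$, and the equations of $C$ lift to generators of the ideal of $V$. We have $\ka(V)\le0$, and equality holds if and only if $V$ has canonical singularities.
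\end{lemma}

\begin{proof}
The coordinate ring of $C$ is Gorenstein. Suppose by induction that the same holds for a general hyperplane section $V_1$ of $V$. Then the maps $H^1(\III_V(k-1))\to H^1(\III_V(k))$ are surjective. These groups vanish for $k\le0$, hence for all $k$. So the coordinate ring of $V_1$ is the quotient of that of $V$ by a linear form. This gives the assertions about the Gorenstein property, $K_V$ and the ideal. As $C$ is smooth, $V$ is regular in codimension $1$, hence normal.

On a resolution, $K_W+rM$ is linearly equivalent to the discrepancy divisor. An exceptional divisor has Iitaka dimension $0$ if it is effective and $-\infty$ otherwise.
\end{proof}

\begin{definition}
In this paper a \textit{Mukai variety of genus $g$} is a variety $V\subset\PP^{g+n-2}$ of dimension $n\ge3$ with canonical singularities whose general curve section is a smooth canonical curve of genus $g\ge3$.
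\end{definition}

A Mukai variety is Fano, so it is rationally connected. Its surface section is a K3 surface with Du Val singularities.

\begin{proposition}
\label{prop:Mukai}
If $\ka(V)=0$, then either $V$ is a Mukai variety of genus $3$, or $V$ is dominated by a Mukai variety of genus $g\ge4$.
\end{proposition}

\begin{proof}
We have $L:=K_X+rM\sim_\QQ0$, so $X$ is of Fano type. Run the $M$-minimal model program. As $\MMM$ has no fixed components, all its steps are small, and they are crepant for the pair $(X,r\MMM)$. So we may assume that $M$ is nef.

Let $\gamma$ be the geometric genus of a curve section of $V$. Then $2\gamma-2\ge\deg V$, whence $\gamma\ge2$ and $\deg V\ge4$. The surface $S_W$ is regular, so $h^0(K_{S_W}+M_W)\ge\gamma$. Lemma~\ref{lemma:lift}, applied to $K_W+(r+1)M_W$, gives
\begin{equation}
\label{eq:nonvan}
H^0(X,L+M)\ne0.
\end{equation}

Let $k$ be the order of $L$ in the class group. Let $X'$ be a small $\QQ$-factorialization of the associated cyclic cover, and let $M'$ be the pull-back of $M$. The cover is \'etale in codimension $1$. Therefore $K_{X'}+rM'\sim0$, the pair $(X',r|M'|)$ is terminal, and $X'$ is of Fano type. The ratio of a section in \eqref{eq:nonvan} and a section of $M$ generates $\CC(X')$ over $\CC(X)$. Hence $|M'|$ defines a birational map.

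Now use the notation of Setup~\ref{setup:pair} for $(X',r|M'|)$. The divisor $N$ is integral and $K_W+rM_W\sim N$. So $K_S\sim0$, and $S$ is a K3 surface by Lemma~\ref{lemma:lift}. Write $p^*M'=M_W+G$ and put $D:=N+M_W+\lceil G\rceil$. Then $H^0(W,D)=H^0(X',M')$ and
\[
D-K_W-rM_W\equiv p^*M'+(\lceil G\rceil-G).
\]
Let $C$ be the pull-back to $S$ of a general member of $|M'|$. The divisor $D|_{S_W}$ is the sum of the pull-back of $C$ and an effective exceptional divisor. By Lemma~\ref{lemma:lift}, the system $|M'|$ cuts out the complete system $|C|$. The latter has no fixed components, so it has no base points \cite[Corollary~3.2]{SD74}. By Lemma~\ref{lemma:surface}, $|M'|$ has no base points either.

Let $V'$ be the image of $X'$ under $|M'|$. Its general curve section is the image of $C$ under the complete canonical system, and this map is birational. Since $\ka(V')=0$, Lemma~\ref{lemma:ACM} shows that $V'$ is a Mukai variety. Its genus satisfies $2g-2=kM^n\ge k\deg V\ge4k$. If $g=3$, then $k=1$ and $V$ is a birational linear projection of the quartic hypersurface $V'$. As $\deg V\ge4$, we get $V=V'$.
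\end{proof}

\section{Tangent lines}
\label{sec:lines}

Recall that a general fiber of the Gauss map $x\mapsto\TT_xV$ is a linear space \cite[(2.10)]{GH79}. We call the dimension of the image of this map the \textit{Gauss rank} of $V$.

\begin{lemma}
\label{lemma:nolines}
A Mukai threefold is not covered by lines. A Mukai variety has Gauss rank at least $3$.
\end{lemma}

\begin{proof}
On a resolution $W$ of a Mukai threefold, a general member $\ell$ of a covering family of lines would have $K_W\cdot\ell\ge-1$, because the singularities are canonical. But a free rational curve has $K_W\cdot\ell\le-2$. For the second assertion, pass to a general threefold section.
\end{proof}

A Mukai variety of genus $3$ is a quartic hypersurface. One of genus $4$ is the intersection of a quadric $Q$ and a cubic. The goal of this section is the following.

\begin{proposition}
\label{prop:lines}
Let $V$ be a Mukai variety of genus $g$. Suppose that either $g=3$ and the Gauss rank is at least $5$, or $g=4$ and $Q$ has rank at least $5$. Then $V$ is unirational.
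\end{proposition}

For a smooth point $x\in V$ define a quadric $\QQQ_x\subset\PP(T_xV)$ as follows. If $g=3$, it consists of the lines that meet $V$ at $x$ with multiplicity at least $3$. If $g=4$, it consists of the tangent lines contained in $Q$. We write $\langle\ ,\ \rangle$ for the bilinear form of $Q$.

\begin{claim}
\label{claim:rank}
There is a dense open set $U\subset V$ over which the quadrics $\QQQ_x$ have constant rank at least $3$, with the following property. Let $\pi:\QQQ\to U$ be the family of these quadrics. For any rational variety $T$ of dimension at most $2$ and any morphism $T\to U$, the variety $T\times_U\QQQ$ is rational.
\end{claim}

\begin{proof}
If $g=3$, then the rank of $\QQQ_x$ is the Gauss rank. A non-degenerate form in at least $5$ variables over $\CC(T)$ is isotropic by the Tsen--Lang theorem. This gives the assertion.

Let $g=4$, and let $V_3\subset\PP^5$ be a general threefold section. We show that $Q$ has rank $3$ on $\TT_xV_3$ for general $x\in V_3$. If $Q\cap\PP^5$ has rank $5$, then its vertex does not lie on $\TT_xV_3$, because $V_3$ is not a cone. Projection from the vertex then identifies $\TT_xV_3$ with a tangent hyperplane of a smooth quadric threefold, and we are done.

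Let $Q\cap\PP^5$ be smooth, and suppose that the rank on $\TT_xV_3$ is less than $3$. Choose a local analytic parametrization $x(u,v,w)\in\CC^6$ of $V_3$ such that $x_u$ is orthogonal to the span $E$ of $x,x_u,x_v,x_w$. Differentiating the orthogonality relations, we get $x_{uu}\in E^\perp$; for example, $\langle x_{uu},x_v\rangle=-\langle x_u,x_{uv}\rangle=0$. But $E^\perp$ is spanned by $x$ and $x_u$. So the $u$-curves are lines, contrary to Lemma~\ref{lemma:nolines}.

It remains to find a rational section of $\pi$ through the smooth points of the fibers. Take a line $\ell\subset Q\cap\TT_xV_3$ and a point $v\in\ell\setminus\{x\}$. The planes in $Q\cap\PP^5$ through $v$ correspond to the lines on a quadric surface of rank at least $3$, and $\ell$ corresponds to a smooth point of this surface. So there is such a plane $\Lambda$ with $x\notin\Lambda$. A point of $\Lambda\cap\TT_xV$ lies on the cone $Q\cap\TT_xV_3$ and is orthogonal to $v$, so it lies on $\ell$. Hence $\Lambda\cap\TT_xV=\{v\}$. Then for general $x'\in V$ the plane $\Lambda$ meets $\TT_{x'}V$ in a single point. The line joining this point to $x'$ gives the required section.
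\end{proof}

Put $\mu:=3$ if $g=3$, and $\mu:=2$ if $g=4$.

\begin{claim}
\label{claim:residual}
For general $(x,\ell)\in\QQQ$ we have $\ell\cap V=\mu x+y$ with $y\ne x$. The map $\rho:\QQQ\dashrightarrow V$, $(x,\ell)\mapsto y$, is dominant.
\end{claim}

\begin{proof}
A general pair $(x,\ell)$ is tangent to a general surface section $S$ at a general point. So it suffices to prove both assertions on $S$. Note that $S$ is not ruled.

If $g=3$, the first assertion is the Monge--Salmon--Cayley theorem: a surface in $\PP^3$ that has a line of contact at least $4$ at its general point is ruled (see \cite{Kol15}). Let $g=4$ and suppose that the contact is at least $3$. Choose a local parametrization $x(u,v)$ of $S$ such that $x$ and $x_u$ span $\ell$. Then $x_{uu}$ lies in the span of $x,x_u,x_v$ and is orthogonal to $x_u$. Since $Q$ has rank $2$ on $\TT_xS$, the vector $x_{uu}$ is a combination of $x$ and $x_u$. So $S$ is ruled, a contradiction.

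Let $\Sigma$ be a component, dominating $S$, of the variety of pairs $(x,\ell)$ tangent to $S$. The map $\rho:\Sigma\dashrightarrow S$ is not constant, since $S$ is not a cone. So a general $y$ is a smooth point of $S$. The lines in $\PP^3$, and those in a smooth quadric threefold, are parametrized by a rational variety. Hence the cycles $\mu x+y$ are all rationally equivalent on the minimal resolution of $S$. Let $\omega\ne0$ be a regular $2$-form on this resolution. Mumford's theorem \cite{Mum68} gives $\rho^*\omega=-\mu\,\pi^*\omega\ne0$. Thus $\Sigma$ dominates $S$ via $\rho$.
\end{proof}

The last computation is modeled on Voisin's one for the variety of lines of a cubic fourfold \cite{Voi04}.

We have $\dim\QQQ=2n-2$, and the map $(\pi,\rho)$ is generically injective. Choose a dense open set $\QQQ^\circ\subset\QQQ$ on which $\pi$ and $\rho$ are smooth morphisms to $U$ and $(\pi,\rho)$ is an immersion. For $m\in\QQQ^\circ$ put
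\[
A_m:=d\pi(\ker d\rho)\subset T_{\pi(m)}V,\qquad
B_m:=d\rho(\ker d\pi)\subset T_{\rho(m)}V.
\]
Both subspaces have codimension $2$, and the differentials induce an isomorphism
\[
\theta_m:T_{\pi(m)}V/A_m\longrightarrow T_{\rho(m)}V/B_m.
\]

\begin{claim}
\label{claim:transversal}
There are $m,m'\in\QQQ^\circ$ such that $\rho(m)=\pi(m')$ and $B_m\ne A_{m'}$.
\end{claim}

\begin{proof}
Suppose not. Then on a dense open set the subspace $B_m=A_{m'}$ depends only on the point $\rho(m)=\pi(m')$. This defines a distribution of codimension $2$. It is integrable, because the closures $R_x$ of the varieties $\rho(\QQQ_x)$ are integral varieties of dimension $n-2$.

Let $L$ be a small analytic piece of a general leaf. Then $\rho$ maps $\pi^{-1}(L)$ locally into one leaf. So $R_x$ is the same for all $x\in L$; let $\Pi$ be its linear span. The lines of $\QQQ_x$ span $\TT_xV$, and a general one joins $x$ to a point of $R_x$. Hence $\TT_xV$ is spanned by $x$ and $\Pi$. If $L\subset\Pi$, then $\TT_xV=\Pi$ along $L$. Otherwise the projection from $\Pi$ has zero differential along $L$, and again $\TT_xV$ is constant along $L$. So the Gauss rank is at most $2$, contrary to Lemma~\ref{lemma:nolines}.
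\end{proof}

\begin{proof}[Proof of Proposition~\textup{\ref{prop:lines}}]
Take $m,m'$ as in Claim~\ref{claim:transversal}. For general $\xi\in T_{\pi(m)}V$, the hyperplane $B_m+\CC\,\theta_m(\xi)$ does not contain $A_{m'}$. Since $V$ is rationally connected, there is a rational curve $\Gamma\to U$ through $\pi(m)$ with such a tangent vector: deform a very free curve on a resolution, keeping the point fixed \cite[IV.3.9]{Kol96}.

The variety $Y:=\Gamma\times_U\QQQ^\circ$ is rational by Claim~\ref{claim:rank}, and $\rho$ maps it to $U$. On the irreducible variety of pairs $(b,m'')\in Y\times\QQQ^\circ$ with $\rho(b)=\pi(m'')$, consider the open condition
\[
d\rho(T_bY)+A_{m''}=T_{\rho(b)}V.
\]
It holds at $(m,m')$. So it holds at some $(b,m'')$ such that a neighborhood of $b$ is isomorphic to an open subset of an affine space. Let $T$ be a general plane through $b$ in this neighborhood. Then $d\rho(T_bT)$ is complementary to $A_{m''}$. Since $\theta_{m''}$ is an isomorphism, the map $T\times_U\QQQ^\circ\to V$ induced by $\rho$ is a submersion at $(b,m'')$. Its source is rational, again by Claim~\ref{claim:rank}.
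\end{proof}

\section{The main theorem}
\label{sec:main}

We first recall what the classification gives in the smooth case.

\begin{theorem}
\label{thm:smooth}
A smooth Mukai variety $V$ of genus $g\ge5$ is unirational.
\end{theorem}

\begin{proof}
For $n=3$ this is classical; see \cite[Ch.~10 and~12]{IP99}. Let $n\ge4$.

Suppose that the Picard number is $1$. If the hyperplane class is divisible, then $V$ is $\PP^5$ or a quadric. Otherwise, by \cite{Muk89}, either $V$ is an intersection of three quadrics, or it is a Gushel--Mukai variety, or $7\le g\le10$. For unirationality in these three cases see \cite{Bea77}, \cite{Deb20} and \cite{KP21}, respectively.

Suppose that the Picard number is greater than $1$. By \cite{Wis90} and \cite{Wis91} (see also \cite[\S12.7]{IP99}), $V$ is rational, or the product of $\PP^1$ and a cubic threefold, or a double cover of $\PP^2\times\PP^2$ branched in bidegree $(2,2)$. Here we use that the polarization is very ample. In the last case both projections are quadric bundles, and a general fiber of one is a rational multisection of the other.
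\end{proof}

\begin{proposition}
\label{prop:g4}
Every Mukai variety $V$ of genus $g\ge4$ is unirational.
\end{proposition}

\begin{proof}
We use induction on $g$ and, for fixed $g$, on $n$. Let $C$ be a general curve section. By the Enriques--Babbage--Petri theorem \cite[III.3]{ACGH}, the quadrics through $C$ cut out either $C$ or a surface of minimal degree. In the second case $C$ is trigonal or a plane quintic. By Lemma~\ref{lemma:ACM}, either $V$ is an intersection of quadrics, or $V$ is a divisor in a variety $Z$ of minimal degree. The latter is a quadric, a rational normal scroll, or a cone over the Veronese surface \cite{EH87}.

\subsection*{Case: $Z$ is a quadric or a scroll.}
If $Z$ is a quadric of rank at least $5$, apply Proposition~\ref{prop:lines}. Otherwise $Z$ is swept out by a pencil of linear spaces of dimension $n$, which cuts out a $g^1_3$ on $C$. So $V$ has a pencil of divisors of degree $3$, and Proposition~\ref{prop:pencil} applies.

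\subsection*{Case: $Z$ is a cone over the Veronese surface.}
Then $g=6$ and $Z=\PP(1^3,2^{n-1})$, with coordinates $x_i$ of weight $1$ and $w_j$ of weight $2$. The divisor $V$ has weighted degree $5$, so its equation is
\[
\sum l_{ij}(x)w_iw_j+\sum c_i(x)w_i+f(x)=0,
\]
where the forms $l_{ij}=l_{ji}$ are linear. The equation involves the $w_j$, since $V$ is rationally connected. If the general fiber of $V\dashrightarrow\PP^2$ is a union of linear spaces, then $V$ is rational. Otherwise the generic fiber is a geometrically integral quadric over $\CC(\PP^2)$. A general plane in the $w$-space, defined over $\CC$, cuts out a smooth conic on it. The points at infinity of this conic are defined over $\CC(\PP^2)(\sqrt\delta)$, where $\delta$ is a quadratic form in $x$. This field is rational over $\CC$, and the quadric becomes rational over it. So $V$ is unirational.

\subsection*{Case: $V$ is an intersection of quadrics.}
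Then $g\ge5$. By Theorem~\ref{thm:smooth} we may assume that $V$ has a singular point $P$. If $V$ is a cone with vertex $P$, then $n\ge4$ by Lemma~\ref{lemma:nolines}, and we apply the induction hypothesis to a general hyperplane section. Otherwise the projection from $P$ is birational onto its image $V_P$, because a line not contained in $V$ meets $V$ in at most two points. The variety $V_P$ has codimension $g-3$ and degree at most $2g-4$. By Lemmas~\ref{lemma:Clifford} and~\ref{lemma:ACM}, either $\ka(V_P)=-\infty$, or $V_P$ is a Mukai variety of genus $g-1\ge4$. We conclude by Proposition~\ref{prop:adj} or by induction.
\end{proof}

\begin{theorem}
\label{thm:main}
Let $V\subset\PP^N$ be a rationally connected variety of dimension $n\ge3$ that is not a quartic hypersurface. Suppose that its surface section is not of general type, or that $\ka(V)\le1$. Then $V$ is unirational.
\end{theorem}

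\begin{proof}
By Proposition~\ref{prop:adj} we may assume that $\ka(V)=0$. Then $V$ is dominated by a Mukai variety of genus at least $4$ by Proposition~\ref{prop:Mukai}. This variety is unirational by Proposition~\ref{prop:g4}.
\end{proof}

\begin{corollary}
\label{cor:main}
The following varieties of dimension $n\ge3$ are unirational:
\begin{enumerate}
\item rationally connected varieties of codimension $c\ge2$ and degree at most $2c+2$;
\item rationally connected varieties whose surface section is birational to an Enriques surface;
\item klt Fano varieties $X$ with a Weil divisor $M$ such that $-K_X\equiv aM$ for some $a\ge n-2$, the system $|M|$ defines a birational map, and $h^0(X,M)\ge n+3$.
\end{enumerate}
\end{corollary}

\begin{proof}
In case (i) we have $\ka\le0$ by Lemmas~\ref{lemma:Clifford} and~\ref{lemma:ACM}. For (ii), note that a quartic surface is birational to a ruled or a K3 surface. In case (iii), let $M'$ be the moving part of $|M|$. Then $-(K_X+rM')$ is pseudo-effective. So the image of $X$ has $\ka\le0$, and it is not a hypersurface.
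\end{proof}

\section{Quartics and $\QQ$-factoriality}
\label{sec:quartic}

\begin{theorem}
\label{thm:quartic}
Let $V\subset\PP^{n+1}$ be a rationally connected quartic hypersurface, $n\ge3$. Then one of the following holds:
\begin{enumerate}
\item $V$ is unirational;
\item $V$ is birational to $V'\times\PP^{n-m}$, where $V'$ is a general linear section of dimension $m\in\{3,4\}$, and $V'$ has $\QQ$-factorial terminal singularities.
\end{enumerate}
If the Gauss rank of $V$ is at least $5$, then \textup{(i)} holds.
\end{theorem}

We need the following result of Koll\'ar and Mella.

\begin{theorem}[{\cite[Corollary~8]{KM17}}]
\label{thm:KM}
Over a field of characteristic $0$, a conic bundle over $\PP^1$ with a rational point and at most $7$ singular geometric fibers is unirational.
\end{theorem}

\begin{lemma}
\label{lemma:conic}
Let $V\subset\PP^4$ be a quartic with canonical singularities. Let $\psi:V\dashrightarrow Z$ be a dominant map to a normal projective surface whose general fiber is a smooth conic. Suppose that $\psi$ induces a morphism on the minimal resolution $S$ of a general hyperplane section. Then $V$ is unirational.
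\end{lemma}

\begin{proof}
The morphism $S\to Z$ has degree $2$, so it defines an involution $\iota$ of the K3 surface $S$. Since $Z$ is rational, $\iota$ is not symplectic, and $S/\iota$ is smooth. Hence $S\to Z$ factors through the minimal resolution of $Z$, and we may assume that $Z$ is smooth. If $Z\not\simeq\PP^2$, then there is a surjective morphism $Z\to\PP^1$. It induces a genus one fibration on every general $S$, and Proposition~\ref{prop:pencil} applies.

Let $Z=\PP^2$. The preimage on $S$ of a general line has self-intersection $2$, so it has genus $2$. Its degree $d$ in $\PP^4$ is therefore at least $4$.

\subsection*{Case $d\ge5$.}
Take a general pencil of lines in $Z$, and let $F$ be a smooth model over $\KK$ of the preimage of its generic member. We may assume that $F$ has a fibration in rational curves over $\PP^1$, with fiber class $f$, and a nef divisor $H$ such that
\[
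H\cdot f=2,\qquad H\cdot(H+K_F)=2,\qquad H^2\ge5.
\]
Run the minimal model program over $\PP^1$, at each step contracting $H$-trivial $(-1)$-curves first. Such curves are pairwise disjoint, since $H\cdot f>0$. A $(-1)$-curve $e$ in a fiber with $H\cdot e=2$ has multiplicity one, so this fiber contains another $(-1)$-curve, which is $H$-trivial. Hence we only contract curves with $H\cdot e\le1$, and the displayed relations are preserved.

On the relatively minimal model, either there are no singular fibers, or $H\equiv-K_F+af$. In the second case the relations give $a=1$ and $K_F^2=H^2-4\ge1$. So there are at most $7$ singular fibers, and Theorem~\ref{thm:KM} applies.

\subsection*{Case $d=4$.}
A curve of degree $4$ and geometric genus $2$ is planar. So the preimages of lines are hyperplane sections of $V$, and $\psi$ is the projection from a line. Since the fibers are conics, this line is double on $V$. The equation of $V$ is
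\[
\sum_{i,j=1}^2q_{ij}(x)w_iw_j+2\sum_{i=1}^2h_i(x)w_i+f(x)=0,\qquad x=(x_1,x_2,x_3),
\]
where $q=(q_{ij})$ is a symmetric matrix of quadratic forms. The generic conic has a point over $\CC(\PP^2)(\sqrt{\det q})$. If this field is rational, we are done. Otherwise the quartic $\det q=0$ consists of four distinct lines through one point, say $o=(0:0:1)$.

Write $q=ax_3^2+bx_3+c$, where $a,b,c$ do not involve $x_3$. If $a\ne0$, we may assume that $a=\diag(1,0)$. As $\det q$ does not involve $x_3$, we get
\[
b_{22}=0,\qquad c_{22}=b_{12}^2,\qquad b_{12}(b_{11}b_{12}-2c_{12})=0.
\]
Then $\det q$ is a square or is divisible by $b_{12}^2$. If $a=0$ and $b\ne0$, then $\det b=0$, and we may assume that $b=\diag(b_{11},0)$. Then $c_{22}=0$ and $\det q$ is a square. Since $\det q$ is reduced, we conclude that $a=b=0$.

So all the $q_{ij}$ are singular at $o$, and hence so is the discriminant octic of the conic bundle. A general line through $o$ meets this octic in at most $7$ distinct points. Apply Theorem~\ref{thm:KM} to the generic such line.
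\end{proof}

\begin{proposition}
\label{prop:nonfact}
Let $V$ be a Mukai variety of genus $3$ that is not both $\QQ$-factorial and terminal. Then $V$ is unirational, or $n\ge4$ and $V$ is birational to $V_3\times\PP^{n-3}$, where $V_3$ is a general threefold section.
\end{proposition}

\begin{proof}
Let $\xi:X\to V$ be a crepant $\QQ$-factorial terminal model \cite{BCHM}, and let $H$ be the pull-back of a hyperplane. Then $K_X+rH\sim0$ and $(X,r|H|)$ is terminal. The variety $X$ is a Mori dream space of Picard number at least $2$. So its effective cone has an extremal ray spanned by a prime divisor $E$ with
\[
e:=H^{n-1}\cdot E>0.
\]
The divisor $E$ is not big. If $e=1$, then $\xi(E)$ is a linear space, and the projection from it has fibers of degree at most $3$. Then Proposition~\ref{prop:pencil} applies. So let $e\ge2$. Run the $E$-minimal model program.

\subsection*{Case $\kappa(X,E)=0$.}
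We get a birational contraction $X\dashrightarrow X'$ whose only exceptional divisor is $E$. After further small modifications, the transform $H'$ of $H$ is nef. Let $W$ be a common log resolution of $X$ and $X'$, and let $M$ be the pull-back of $H$. Then $K_W+rM\sim N$, where $N$ is effective and exceptional over $X$. The pull-back of $H'$ is $M+G$, where $G$ is effective and exceptional over $X'$.

The coefficient of $E$ in $G$ is positive. Indeed, otherwise $G$ is exceptional and nef over $X$, so $G=0$ by the negativity lemma. Then $H^0(X',kH')=H^0(X,kH)$ for all $k$. But the left-hand side contains $H^0(X,kH+E)$, which is larger for $k\gg0$ because $\xi_*\OOO_X(E)\supsetneq\OOO_V$.

Put $D:=N+M+\lceil G\rceil$, so that $H^0(W,D)\subset H^0(X',H')$. Let $S_W$ be the intersection of $r$ general members of $|M|$. Let $C$ be the irreducible curve cut out on it by the proper transform of $E$. We have $\chi(\OOO_{S_W})=2$ and $K_{S_W}\cdot M=0$. Riemann--Roch gives
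\[
h^0(S_W,D)\ge h^0(S_W,K_{S_W}+M+C)\ge3+e+p_a(C)\ge5.
\]
By Lemma~\ref{lemma:lift} all these sections extend to $W$. On the other hand, $H^0(W,M)$ restricts to a space of dimension $4$. Hence $h^0(X',H')>n+2$.

So $|H'|$ maps $X'$ birationally onto a variety that is not a hypersurface. This variety has $\ka\le0$, since $K_{X'}+rH'\sim0$. It is unirational by Theorem~\ref{thm:main}.

\subsection*{Case $\kappa(X,E)>0$.}
A multiple of $E$ moves without fixed components. So we get a small modification $X\dashrightarrow X'$ and a contraction $X'\to Z$ with $0<\dim Z<n$. The pair $(X',r|H'|)$ is terminal. By Lemma~\ref{lemma:surface}, the minimal resolution $S$ of a surface section of $V$ has a morphism to $Z$. If $\dim Z=1$, this morphism is a genus one fibration, and Proposition~\ref{prop:pencil} applies.

Let $\dim Z\ge2$, and let $F$ be a resolution of a general fiber on which the hyperplane class $M$ is base point free. Then $F$ is rationally connected, and $K_F+rM$ is linearly equivalent to an effective exceptional divisor. So $h^0(K_F+rM)=1$, and Lemma~\ref{lemma:Hilb} applies with $s=r-1$. There are two possibilities.

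If $\dim Z=3$, the fibers are linear spaces, and $V$ is birational to $V_3\times\PP^{n-3}$. If $\dim Z=2$, the fibers are irreducible quadrics. Then $V_3$ is unirational by Lemma~\ref{lemma:conic}. After the base change $V_3\dashrightarrow Z$ the generic quadric has a smooth rational point. So $V$ is unirational.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:quartic}}]
By Lemmas~\ref{lemma:Clifford} and~\ref{lemma:ACM} and Proposition~\ref{prop:adj}, we may assume that $V$ is a Mukai variety. Let $m$ be its Gauss rank. If $m\ge5$, apply Proposition~\ref{prop:lines}. Otherwise $m\in\{3,4\}$ by Lemma~\ref{lemma:nolines}. The Gauss map shows that $V$ is birational to $V'\times\PP^{n-m}$, where $V'$ is a general linear section of dimension $m$. Now apply Proposition~\ref{prop:nonfact} to $V'$ and then, if necessary, to its threefold section.
\end{proof}

\section{Fano threefolds}
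\label{sec:Fano}

\begin{theorem}
\label{thm:Fano}
Let $X$ be a singular Fano threefold with canonical Gorenstein singularities and $(-K_X)^3\ge6$. Then $X$ is unirational.
\end{theorem}

When $-K_X$ is not very ample we use del Pezzo fibrations, following \cite[Proposition~A.1]{Pro26}.

\begin{lemma}
\label{lemma:dP}
Let $X\dashrightarrow\PP^1$ be a dominant map from a rationally connected threefold. Suppose that its generic fiber is birational to a normal Gorenstein del Pezzo surface $F$ over $\KK$, and that $F$ is singular or $K_F^2\ge2$. Then $X$ is unirational.
\end{lemma}

\begin{proof}
If the singularities of $F$ are not Du Val, then its minimal resolution is a $\PP^1$-bundle over a curve of genus one, with the exceptional curve as a section \cite{HW81}. So $X$ is birational to the product of $\PP^1$ and a surface, and it is rational.

Otherwise $F(\KK)$ is dense. Run the minimal model program on the minimal resolution of $F$. It ends with a conic bundle with $K^2\ge1$, or with a smooth del Pezzo surface of degree at least $2$. The former is unirational by Theorem~\ref{thm:KM}. The latter has a general $\KK$-point, so it is unirational by \cite[Theorem~IV.7.8]{Man74} and \cite[Corollary~3.3]{STVA14}.
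\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:Fano}}]
If $-K_X$ is very ample, then $X$ is a Mukai variety of genus at least $4$, and Proposition~\ref{prop:g4} applies. Otherwise $|-K_X|$ has base points or defines a double cover. By the classifications in \cite{JR06} and \cite{PCS05}, and since $(-K_X)^3\ge6$, one of the following holds:
\begin{enumerate}
\item $X$ is the product of $\PP^1$ and a Du Val del Pezzo surface of degree $1$;
\item $X$ is birational to a normal double cover of a $\PP^2$-bundle over $\PP^1$ whose branch divisor has degree $4$ on the fibers;
\item $X$ is a sextic $z^2=ay^3+\phi_2(x)y^2+\phi_4(x)y+\phi_6(x)$ in $\PP(1^3,2,3)$.
\end{enumerate}
In case (i) the threefold is rational, and in case (ii) Lemma~\ref{lemma:dP} applies. Consider case (iii).

Let $a=0$. If $\phi_2=0$, then the equation is linear in $y$, and $\phi_4\ne0$ because $X$ is not a cone. So $X$ is rational. If $\phi_2\ne0$, then over the rational field $\CC(\PP^2)(\sqrt{\phi_2})$ the equation takes the form $uv=\mathrm{const}$. So $X$ is unirational.

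Let $a\ne0$. Then $X$ is smooth at the base point of $|\OOO_X(1)|$, so the members through a singular point $P$ form a pencil. Its generic member $F$ is a sextic in $\PP(1^2,2,3)$ over $\KK$, singular at $P$. If $F$ is normal, apply Lemma~\ref{lemma:dP}. Otherwise the cubic polynomial in $y$ has a multiple factor. Then $F$ is birational to a surface $z^2=y+\phi$, which is rational over $\KK$.
\end{proof}

\end{document}
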